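\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cV{\mathcal{V}}
\newcommand\cW{\mathcal{W}}
\newcommand\de\delta
\newcommand\ep\varepsilon
\newcommand\ka\kappa
\newcommand\De\Delta
\newcommand\La\Lambda
\newcommand\Om\Omega
\newcommand\lan\langle
\newcommand\ran\rangle
\newcommand\thalf{\tfrac12}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Remark}[theorem]{Remark}
\newenvironment{remark}{\begin{Remark}\rm}{\end{Remark}}
\newcommand\Proof{\smallskip\noindent{\bf Proof}\quad}

\begin{document}
\title{Bulk universality for discrete orthogonal\\ and symplectic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
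\maketitle

\begin{abstract}
Bulk universality is proved for the discrete analogues of the orthogonal and
symplectic random matrix ensembles. The local limits are explicit Pfaffian
processes on $\ZZ$ which depend only on the local density. The potential has
to be continuous, with a mild bound on its increments, and to have bounded
second differences near the point considered. Any number of bands, gaps and
saturated regions may occur, and the lattice may be nonuniform. In the
symplectic case the proof rests on a skew symmetric difference operator
$[D,X]$, whose inverse on polynomials is a commutator $[K,X]$ with $K$
positive. No asymptotics of orthogonal or skew orthogonal polynomials are
needed. As an application we obtain the local statistics on the axis of a
boxed symmetric plane partition.
\end{abstract}

\section{Introduction}
Many models of random tilings and random partitions lead to particles on a
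lattice which repel each other through a Vandermonde determinant. Let
$\Om=\{0,1,\ldots,N\}$, let $y_0<\cdots<y_N$ be real, and let $h$ be a
positive function on $\Om$. For $J\subset\Om$ put
\begin{equation}
W(J):=\prod_{x,x'\in J,\;x<x'}(y_{x'}-y_x)\;\prod_{x\in J}h(x).
\label{eq:W}
\end{equation}
If sets $J$ of $n$ elements are drawn with probability proportional to
$W(J)^2$, we have a {\em discrete orthogonal polynomial ensemble}, the lattice
version of a unitary matrix model ($\beta=2$). Baik, Kriecherbauer, McLaughlin
\& Miller \cite{BKMM} proved, for analytic potentials with a generic
equilibrium measure, that its local limit in the bulk is the discrete sine
process.

The cases $\beta=4$ and $\beta=1$ come from the first power of $W$. A {\em run}
of $J$ is a maximal block of consecutive elements. Call $J$ {\em paired} if all
its runs have even length, so that it splits uniquely into {\em pairs}
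$\{x,x+1\}$. Draw $J$ with probability proportional to $W(J)$ from one of the
following three classes of $n$-element sets.
\begin{itemize}
\item[(S)] $J$ is paired ($n$ even). This is the {\em discrete symplectic
ensemble}. For $y_x=x$ the left ends $x_i$ of the pairs have weight
\begin{equation}
\prod_{i<j}(x_j-x_i)^2\bigl((x_j-x_i)^2-1\bigr)\prod_i w(x_i),
\qquad w(x)=h(x)h(x+1).
\label{eq:sympl}
\end{equation}
\item[(O)] $\Om\setminus J$ is paired ($N+1-n$ even). Then consecutive
particles have odd distance. This is the {\em discrete orthogonal ensemble}.
\item[(F)] $J$ is arbitrary. This second orthogonal ensemble describes lozenge
tilings along a {\em free boundary}.
\end{itemize}

Ensembles (S) and (O) were studied by Borodin \& Strahov \cite{BS}, who
expressed their kernels through orthogonal polynomials when $w(x+1)/w(x)$ is
rational. Forrester \& Li \cite{FL} made (S) explicit for classical weights on
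linear and exponential lattices. For weights coming from Pfaffian Schur
measures there are contour integral formulas, from which local limits can be
read off; see \cite{FNR}, \cite{BR}, \cite{BBNV}. For general weights, kernels
can be computed numerically \cite{EJS}.

For $y_x=x$, (S) and (O) are the cases $\beta=4$ and $\beta=1$ of the discrete
$\beta$-ensembles of Borodin, Gorin \& Guionnet \cite{BGG}, who found the global
fluctuations (see \cite{DK} for quadratic lattices). Guionnet \& Huang
\cite{GH} proved rigidity and universality at the edge. On the real line, bulk
universality for $\beta=1,4$ is due to Deift \& Gioev \cite{DG} and Shcherbina
\cite{Sh}, and for general $\beta$ to Bourgade, Erd\H{o}s \& Yau \cite{BEY}.
These results do not transfer to the discrete bulk, where the lattice survives
in the limit. To my knowledge, bulk universality for general weights has
remained open for (S), (O) and (F). It is proved in this paper.

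Let $N\to\infty$ with $n/N\to m\in(0,1)$, and let $y_x=NY(x/N)$, where
$Y\in C^3[0,1]$ and $Y'>0$. Fix $\xi\in(0,1)$ and write
$\De f(x):=f(x+1)-f(x)$. The weight $h$ depends on $N$, and we assume, uniformly
in $x$:
\begin{itemize}
\item[(H1)] $\log h(x)=-NV(x/N)+c_N+o(N)$, with $V$ continuous on $[0,1]$ and
$c_N$ independent of $x$;
\item[(H2)] $\De\log h(x)=O(\log N)$;
\item[(H3)] $\De^2\log h(x)=O(1/N)$ for $x/N$ in a neighbourhood of $\xi$.
\end{itemize}
Put $U^\rho(u):=\int_0^1\log|Y(u)-Y(t)|\,\rho(t)\,dt$. Among the densities
$0\le\rho\le1$ of mass $m$ there is a unique one, the {\em equilibrium density},
which maximizes $\int(\thalf U^\rho-V)\rho$. It is characterized by the existence
of a constant $\ell$ such that
\begin{equation}
\rho=1\ \text{ a.e.\ on }\{U^\rho-V>\ell\},\qquad
\rho=0\ \text{ a.e.\ on }\{U^\rho-V<\ell\}
\label{eq:EL}
\end{equation}
(Rakhmanov \cite{Ra}, Dragnev \& Saff \cite{DS}, applied in the variable
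$Y(u)$). Call $\xi$ a {\em bulk point} if $\rho$ is continuous at $\xi$ and
$0<\rho(\xi)<1$. For $0<\ka<\pi$ and $d\in\ZZ$ define
\begin{align}
S_\ka(d)&:=\frac1{2\pi}\int_0^\ka\frac{\sin d\theta}{\sin\theta}\,d\theta,
\label{eq:Sk}\\
A_\ka(d)&:=\frac1\pi\int_\ka^\pi\cot\tfrac\theta2\,\sin d\theta\,d\theta
-\frac1\pi\int_0^\ka\tan\tfrac\theta2\,\sin d\theta\,d\theta .
\label{eq:Ak}
\end{align}

\begin{theorem}
\label{th:main}
Assume {\rm(H1)--(H3)}. Let $\xi$ be a bulk point, put $\ka=\pi\rho(\xi)$, and
let $x_N\in\Om$ with $x_N/N\to\xi$. Fix integers $a_1<\cdots<a_{2k}$.

{\rm(a)} In ensemble {\rm(S)}, if $a_{2i}=a_{2i-1}+1$ for all $i$, then
\[
\PP\bigl(\{x_N+a_{2i-1},x_N+a_{2i}\}\text{ is a pair of $J$ for all }i\bigr)
\to\Pf\bigl[S_\ka(a_j-a_i)\bigr]_{i,j=1}^{2k}.
\]

{\rm(b)} In ensemble {\rm(O)} the same holds for the pairs of
$\Om\setminus J$, with $\ka$ replaced by $\pi-\ka$.

{\rm(c)} In ensemble {\rm(F)} put $\sigma_a:=(-1)^{\#\{x\in J:\,x<a\}}$. Then
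\[
\EE\,\sigma_{x_N+a_1}\cdots\sigma_{x_N+a_{2k}}
\to\Pf\bigl[A_\ka(a_j-a_i)\bigr]_{i,j=1}^{2k}.
\]
In each case $J-x_N$ converges in law to a translation invariant process on
$\ZZ$ which depends only on $\rho(\xi)$.
\end{theorem}

The last sentence follows from (a)--(c), since $\sigma_a\sigma_{a+1}$ equals $-1$
precisely if $a\in J$. The theorem also applies on an infinite lattice whenever
all particles lie in an interval of length $O(n)$ with probability tending to
one, because we can condition on that event. Other values of $\beta$ are not
treated here.

The operators in the proof resemble those of Koornwinder \cite[\S2]{K}. He formed the
commutator $L=[D,X]$ of a symmetric operator $D$ with multiplication by the
variable. This $L$ is skew symmetric, and it acts tridiagonally on orthogonal
polynomials which are eigenfunctions of $D$. He also showed how to pass back
from $L$ to a symmetric operator. Now the correlations in (S) are Pfaffians of
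the inverse $S$ of such a commutator, compressed to polynomials of degree less
than $n$. For a general weight tridiagonality is lost, but $S$ too is related to a
symmetric operator. We have $S=[K,X]$, where $K$ is positive
semidefinite and has nonnegative entries. This positivity replaces all
asymptotic formulas.

The algebra is collected in \S\ref{sec:gen}. In \S\ref{sec:pol} we determine the
frequencies which weighted polynomials can have near a bulk point. Ensemble (S)
is treated in \S\ref{sec:S}, and (O) and (F) in \S\ref{sec:O}. The application
to plane partitions is in \S\ref{sec:pp}.

\medskip\noindent
{\bf Conventions}\\
Functions on $\Om$ are column vectors, $\lan f,g\ran:=\sum_xf(x)g(x)$ and
$(Xf)(x):=y_xf(x)$. By $\cV$ we denote the space of functions $h(x)G(y_x)$, with
$G$ a polynomial of degree less than $n$. For a matrix $L$, $L_J$ is the
principal submatrix with indices in $J$. If $f$ is a function on $\ZZ$ of
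polynomial growth, then $\hat f(\theta):=\sum_af(a)e^{-ia\theta}$ is a distribution
on $\RR/2\pi\ZZ$. Constants $C$ do not depend on $N$ and may change from line to
line.

\section{The general form of the correlation kernel}
\label{sec:gen}
Let $\Phi$ be the $n\times(N+1)$ matrix with entries $h(x)y_x^j$ ($0\le j<n$).
Its rows span $\cV$, and its maximal minors are the numbers $W(J)$. Let $n$ be
even and let $L$ be a real skew symmetric matrix on $\Om$. Put
\[
B:=\Phi L\Phi^T,\qquad Z:=\Pf B,\qquad S:=-\Phi^TB^{-1}\Phi,
\]
assuming that $Z\ne0$. The first proposition is standard; see for instance
\cite{BR}.

\begin{proposition}
\label{th:wick}
We have $Z=\sum_{|J|=n}\Pf(L_J)\,W(J)$, and
\begin{equation}
Sf\in\cV,\qquad LSf+f\perp\cV\qquad\text{for every }f.
\label{eq:basic}
\end{equation}
If $L$ is replaced by $L+\sum_{i<j}C_{ij}(f_if_j^T-f_jf_i^T)$, with $C$ a skew
symmetric $r\times r$ matrix, then $Z$ is multiplied by
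\begin{equation}
\sum_{P\subset\{1,\ldots,r\},\;|P|\text{ even}}
\Pf(C_P)\,\Pf\bigl[\lan f_i,Sf_j\ran\bigr]_{i,j\in P}.
\label{eq:wick}
\end{equation}
\end{proposition}
\Proof
Formula \eqref{eq:basic} follows from $\Phi LS=-\Phi$. Let $\Phi_x$ be the
columns of $\Phi$, and consider
$\omega=\sum_{x<x'}L(x,x')\,\Phi_x\wedge\Phi_{x'}$ in the exterior algebra of
$\RR^n$. Then $Z$ is the top coefficient of $e^\omega$, which gives the formula
for $Z$. The top coefficient of
$e^\omega\wedge\varphi_1\wedge\cdots\wedge\varphi_{2s}$ is
$Z\,\Pf[-\varphi_i^TB^{-1}\varphi_j]$, as one checks in a basis in which $\omega$
has standard form. Taking $\varphi_i=\Phi f_i$ yields \eqref{eq:wick}.
\qed

\medskip
For ensemble (S) we take the symmetric tridiagonal matrix $D$ with
$D(x,x+1)=(y_{x+1}-y_x)^{-1}$, and
\begin{equation}
L:=[D,X],\qquad (Lf)(x)=f(x+1)-f(x-1),
\label{eq:L}
\end{equation}
where $f(-1)=f(N+1)=0$. Then $\Pf(L_J)$ is $1$ if $J$ is paired and $0$
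otherwise, so $Z$ is the partition function. Multiply each $L(x,x+1)$ by $1+t_x$
and compare coefficients in \eqref{eq:wick}. For $x_1<\cdots<x_{2k}$ with
$x_{2i}=x_{2i-1}+1$ this gives
\begin{equation}
\PP\bigl(\{x_{2i-1},x_{2i}\}\text{ is a pair of $J$ for all }i\bigr)
=\Pf\bigl[S(x_i,x_j)\bigr].
\label{eq:corr}
\end{equation}

\begin{proposition}
\label{th:comm}
For $L$ as in \eqref{eq:L} we have $S=[K,X]$, that is,
$S(x,x')=(y_{x'}-y_x)K(x,x')$, where
\begin{equation}
K(x,x'):=\frac1Z\sum_{J\text{ paired},\;|J|=n-2}W(J)\,Q_J(x)\,Q_J(x'),\qquad
Q_J(x):=h(x)\prod_{t\in J}(y_x-y_t).
\label{eq:K}
\end{equation}
The matrix $K$ is positive semidefinite, its entries are nonnegative, and its
columns lie in $\cV$.
\end{proposition}
\Proof
By the previous proof, $Z\,S(x,x')$ is the top coefficient of
$e^\omega\wedge\Phi_x\wedge\Phi_{x'}$. This is the sum of the Vandermonde
determinants $\det(\Phi_J,\Phi_x,\Phi_{x'})$ over paired $J$ with $n-2$ elements,
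which proves the formula. Clearly $K$ is a Gram matrix and $Q_J\in\cV$. Finally
$Q_J\ge0$ on $\Om$, since $(y_x-y_t)(y_x-y_{t+1})\ge0$ for all $x,t$.
\qed

\begin{remark}
Formula \eqref{eq:K} is a lattice form of the Heine type representations in
skew orthogonal theory; compare Eynard \cite{Ey}. The setting of \cite{K} is the
special case where $\lan hf,L(hg)\ran$ equals $\lan f,[\mathcal D,X]g\ran_0$, for
an inner product $\lan\,,\ran_0$ whose orthogonal polynomials are eigenfunctions
of $\mathcal D$. The $q$-Racah polynomials are an example. The structure relation
then makes $B$ tridiagonal in the orthogonal basis, so it can be inverted
explicitly. This is the mechanism behind the classical cases in \cite{AFNM} and
\cite{FL}.
\end{remark}

We also need particle-hole duality (see \cite{Bo}, \cite{BKMM}). Put
\[
\tilde h(x):=\Bigl(h(x)\prod_{t\ne x}|y_x-y_t|\Bigr)^{-1},
\]
and let $\tilde W$ be given by \eqref{eq:W} with $\tilde h$ instead of $h$.

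\begin{proposition}
\label{th:dual}
$W(J)$ is a constant multiple of $\tilde W(\Om\setminus J)$. The space
$\cV^\perp$ consists of the functions $(-1)^x\tilde h(x)G(y_x)$ with
$\deg G<N+1-n$. The weight $\tilde h$ satisfies {\rm(H1)--(H3)}, and for $N+1-n$
particles its equilibrium density is $1-\rho$.
\end{proposition}
\Proof
For the first statement, sort the factors $y_{x'}-y_x$ according to whether $x$
and $x'$ lie in $J$. The second follows by counting dimensions, since
$\sum_xp(y_x)/\prod_{t\ne x}(y_x-y_t)=0$ if $\deg p<N$. Next,
\[
\prod_{t\ne x}|y_x-y_t|=x!\,(N-x)!\,\prod_{t\ne x}Y[x/N,t/N],
\]
where the divided difference $Y[u,t]$ is positive and of class $C^2$. With
Stirling's formula this gives (H1)--(H3), with potential $\tilde V=U^1-V$. Since
$U^{1-\rho}-\tilde V=V-U^\rho$, the density $1-\rho$ satisfies \eqref{eq:EL}.
\qed

\section{Weighted polynomials near a bulk point}
\label{sec:pol}
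From now on the assumptions of Theorem \ref{th:main} are in force. The results
of this section hold for every sequence $x_N$ with $x_N/N\to\xi$. We first show
that $\cV$ contains approximate plane waves of all frequencies below $\ka$.
Polynomials are built by discretizing a measure, as is usual in weighted
approximation \cite{To}.

\begin{proposition}
\label{th:wave}
Let $0<\ka'<\ka$. There is $\ep>0$ with the following property. If
$|\theta|\le\ka'$, then for large $N$ there are complex polynomials $G_N$ of
degree at most $(m-\ep)N$ such that $g_N(x):=h(x)G_N(y_x)$ satisfies
\[
|g_N|\le1\text{ on }\Om,\qquad g_N(x_N)=1,\qquad
g_N(x_N+a)\to e^{ia\theta}\quad(a\in\ZZ).
\]
\end{proposition}
\Proof
We may take $c_N=0$ in (H1). Write $\rho_0:=\rho(\xi)$ and $u:=x/N$.

{\em Step 1: a model function.}
Put $\La(\zeta):=\int_{-1}^1\log|\zeta-s|\,ds$ for complex $\zeta$. This function
is continuous and equals $2\log|\zeta|+o(1)$ at infinity. On each horizontal line
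it is even and strictly increasing in $|\mathrm{Re}\,\zeta|$. On $(-1,1)$ we have
$\La''(v)=2/(1-v^2)$. Choose $\rho_1$ with $\ka'/\pi<\rho_1<\rho_0$ and put
\[
H_\tau(v):=\rho_1\La(v-\tau+i\eta)-\rho_0\La(v)\qquad(v\in\RR).
\]
As $\eta,\tau\to0$, $H_\tau$ tends to $-(\rho_0-\rho_1)\La$, uniformly on $\RR$ and
in $C^2[-\thalf,\thalf]$. So we can fix $\eta,\tau_0,c>0$ such that, for
$|\tau|\le\tau_0$,
\begin{gather}
H_\tau''(v)\le-c\quad(|v|\le\thalf),\qquad
H_\tau(v)\le H_\tau(0)-c\log(2+|v|)\quad(|v|\ge\thalf),
\label{eq:H}\\
\rho_1\int_{-1}^1\frac{\eta\,ds}{(s+\tau)^2+\eta^2}>\ka'.
\label{eq:phase}
\end{gather}
Note also that $H_{\tau_0}'(0)<0<H_{-\tau_0}'(0)$.

{\em Step 2: the polynomial.}
Let $F(u):=\int_0^u\rho$. Let $J_*$ consist of $N$ and of those $x<N$ for which
$\lfloor NF(u+1/N)\rfloor>\lfloor NF(u)\rfloor$. Then
$N^{-1}\sum_{t\in J_*}\de_{t/N}$ converges weakly to $\rho(u)\,du$. If
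$x\notin J_*$, then $\rho$ is not a.e.\ equal to $1$ on $[u,u+1/N]$. Since
$U^\rho-V$ is continuous, \eqref{eq:EL} gives
\begin{equation}
U^\rho(u)-V(u)\le\ell+o(1)\quad\text{uniformly for }x\notin J_*.
\label{eq:holes}
\end{equation}
It also gives $U^\rho-V=\ell$ near $\xi$. For small $r>0$ put
\[
I:=[\xi-r,\xi+r],\qquad v:=\frac{Y(u)-Y(\xi)}{rY'(\xi)}\,,\qquad
M:=\lfloor2\rho_1rN\rfloor,\qquad s_j:=\frac{2j}M-1,
\]
and, with signs $\epsilon_j=\pm1$ to be chosen later,
\begin{equation}
g(x):=h(x)\prod_{t\in J_*,\;t/N\notin I}\bigl(Y(u)-Y(t/N)\bigr)\;
\prod_{j=1}^M(v-\tau-s_j-i\epsilon_j\eta).
\label{eq:g}
\end{equation}
This is $h(x)$ times a polynomial in $y_x$ of degree
$(m-\int_I\rho+2\rho_1r)N+o(N)$. For small $r$ the degree is at most $(m-\ep)N$,
with $\ep=(\rho_0-\rho_1)r$. The modulus $|g|$ does not depend on the signs.

{\em Step 3: the modulus.}
Below, $o(1)$ refers to $N\to\infty$ with $r$ fixed, and $\de_r$ denotes
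quantities which tend to $0$ with $r$. All estimates are uniform in $x$ and in
$|\tau|\le\tau_0$.

The logarithm of the modulus of the first product in \eqref{eq:g}, divided by
$N$, is at most
$\int_{[0,1]\setminus I}\log|Y(u)-Y(t)|\,\rho(t)\,dt+o(1)$. To see this, truncate
the logarithm from below, use weak convergence, and remove the truncation, which
is possible because $\rho\le1$. There is equality if $|v|\le\thalf$. The product
vanishes if $x\in J_*$ and $u\notin I$. Hence, by (H1) and \eqref{eq:holes},
\[
N^{-1}\log|g(x)|\le\ell-\int_I\log|Y(u)-Y(t)|\,\rho(t)\,dt
+r\rho_1\La(v-\tau+i\eta)+o(1),
\]
again with equality if $|v|\le\thalf$. Rescale the integral and use the
continuity of $\rho$ at $\xi$. With a constant $C_r$ we obtain
\begin{equation}
(rN)^{-1}\log|g(x)|\le C_r+H_\tau(v)+\de_r\log(2+|v|)+o(1).
\label{eq:upper}
\end{equation}
For $|v|\le\thalf$ the opposite inequality holds with $-\de_r$ in place of
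$\de_r$.

For $|v|\le\thalf$ consider the contributions to $rN\De^2\log|g(x)|$. That of $h$
is $O(r)$, by (H3). That of the first product tends, as $N\to\infty$, to
\[
-rY'(u)^2\int_{[0,1]\setminus I}\frac{\rho(t)\,dt}{(Y(u)-Y(t))^2}
+O\bigl(r\log\tfrac1r\bigr).
\]
As $r\to0$ this tends to $-\rho_0\int_{|s|>1}(v-s)^{-2}ds=-\rho_0\La''(v)$. That of
the second product is $\rho_1\partial_v^2\La(v-\tau+i\eta)+O(r)+o(1)$. So
\begin{equation}
\bigl|rN\De^2\log|g(x)|-H_\tau''(v)\bigr|\le\de_r+o(1)\qquad(|v|\le\thalf).
\label{eq:second}
\end{equation}

Now fix $r$ small and let $N$ be large. By \eqref{eq:H}, \eqref{eq:upper} and
\eqref{eq:second}, $\log|g|$ is concave for $|v|\le\thalf$, and
$|g(x)|<|g(x_N)|$ for $|v|\ge\thalf$. By concavity, $\De\log|g(x_N)|$ lies between
the slopes of chords to the left and to the right of $x_N$. So, by the two-sided
form of \eqref{eq:upper}, it is as close as we wish to $H_\tau'(0)$ if $r$ was
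chosen small enough. It therefore has opposite signs at $\tau=\pm\tau_0$, and we
can choose $\tau=\tau_N$ such that it vanishes. Then $|g|$ attains its maximum
over $\Om$ at $x_N$. Moreover $|g(x_N+a)/g(x_N)|\to1$, by \eqref{eq:second}.

{\em Step 4: the phase.}
For fixed $a$, the argument of $g(x_N+a)/g(x_N)$ equals
\[
\frac a{rN}\sum_{j=1}^M\frac{\epsilon_j\,\eta}{(s_j+\tau)^2+\eta^2}+o(1).
\]
If all $\epsilon_j=1$, the coefficient of $a$ exceeds $\ka'$ for large $N$, by
\eqref{eq:phase}. If all $\epsilon_j=-1$, it is below $-\ka'$. Changing one sign
changes it by $O(1/N)$. So the signs can be chosen such that it tends to $\theta$.
Put $g_N:=g/g(x_N)$.
\qed

\begin{proposition}
\label{th:spec}
Let $f_N$ be functions on $\Om$ with $|f_N(x)|\le C(1+|x-x_N|)^p$. Suppose that
$f_N(x_N+a)\to f(a)$ for all $a\in\ZZ$, along a subsequence.

{\rm(i)} If $f_N\perp\cV$, then $\hat f$ vanishes on $(-\ka,\ka)$.

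{\rm(ii)} If $f_N\in\cV$, then $\hat f$ is supported in $[-\ka,\ka]$.
\end{proposition}
\Proof
Take $\ka'$, $\ep$ and $g_N$ as above. Put $R:=Y(1)-Y(0)$ and
$t:=(y_x-y_{x_N})/(RN)\in[-1,1]$. For $\de>0$ choose odd integers $j$ with
$j/N\to\de R/Y'(\xi)$. Then $b_N:=\sin(j\arcsin t)/(jt)$ is a polynomial in $y_x$
of degree $j-1$. At $x=x_N+a$ it is bounded by $C_\de/(1+|a|)$ and tends to
$\sin(\de a)/(\de a)$. Fix an integer $\nu\ge p+2$. For all small $\de$ we have
$g_Nb_N^\nu\in\cV$, so $\lan f_N,g_Nb_N^\nu\ran=0$ in case (i). Dominated
convergence gives
\[
\sum_af(a)\Bigl(\frac{\sin\de a}{\de a}\Bigr)^\nu e^{ia\theta}=0
\qquad(|\theta|\le\ka').
\]
As $\de\to0$, the left-hand side tends to $\hat f(-\theta)$ in the sense of
distributions. This proves (i).

For (ii), apply the same argument to $\tilde h$. By Proposition \ref{th:dual}, the
Fourier transform of $(-1)^af(a)$ then vanishes for $|\theta|<\pi-\ka$.
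\qed

\medskip
Proposition \ref{th:spec} gives no information at the frequencies $\pm\ka$. A
contribution from there will be excluded because it would produce a negative
variance. Let $\cW$ be the real span of the functions $1$, $\cos\ka a$,
$\sin\ka a$ on $\ZZ$.

\begin{proposition}
\label{th:var}
Let $T(a,b)=T_0(b-a)+E(a,b)$, where $T_0(d)\to c_0$ as $d\to+\infty$ and where
$E\in\cW\otimes\cW$ is skew symmetric. Suppose that a bounded positive
semidefinite kernel $\Gamma$ on $\ZZ$ satisfies
\begin{equation}
\Gamma(a,b)=T(a,b+1)\,T(a+1,b)-T(a,b)\,T(a+1,b+1)\qquad(b\ge a+2).
\label{eq:cov}
\end{equation}
Then $E=0$.
\end{proposition}
\Proof
Put $e(a):=E(a,a+1)$. Since $\dim\cW=3$, the Pfaffian of $E$ on the four points
$a,a+1,b,b+1$ vanishes. Hence, as $b-a\to+\infty$,
\[
\Gamma(a,b)=-e(a)e(b)-c_0\,\De_a\De_bE(a,b)+o(1).
\]
The average of a trigonometric polynomial over the triangle $1\le a<b\le R$ tends
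to its constant term. The constant term of $e(a)e(b)\De_a\De_bE(a,b)$ is zero, by
skew symmetry. Therefore
\[
0\le\lim_{R\to\infty}R^{-2}\sum_{a,b=1}^Re(a)e(b)\Gamma(a,b)
=-\Bigl(\lim_{R\to\infty}R^{-1}\sum_{a=1}^Re(a)^2\Bigr)^2,
\]
so $e=0$. Now $E(a,b)=\alpha\sin\ka(b-a)+\phi(a)-\phi(b)$, with $\phi$ a
combination of $\cos\ka a$ and $\sin\ka a$. Since $0<\ka<\pi$, the identity
$e=\alpha\sin\ka-\De\phi=0$ forces $\alpha=0$ and $\phi=0$.
\qed

\begin{remark}
Identifying subsequential limits of kernels through their Fourier support goes
back, for $\beta=2$ on the real line, to Lubinsky \cite{Lu}. In our setting the
case $\beta=2$ is immediate. The columns of the orthogonal projection onto $\cV$
are bounded in $\ell^2$, so by Proposition \ref{th:spec} its kernel tends to
$\sin(\ka d)/(\pi d)$. Thus the discrete sine limit of \cite{BKMM} also holds
under (H1) and (H3).
\end{remark}

\section{The symplectic ensemble}
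\label{sec:S}
Let $L$, $S$ and $K$ be as in \eqref{eq:L} and Proposition \ref{th:comm}. We begin
with a crude bound.

\begin{proposition}
\label{th:crude}
There is $C_0>0$ such that, for large $N$, we have $K(x,x')\le N^{C_0}$ whenever
$x\ne x'$, and $K(x,x)\le N^{C_0}$ whenever $|x-x_N|\le\sqrt N$.
\end{proposition}
\Proof
Let $x<x'$. By \eqref{eq:K}, $Z\,S(x,x')$ is the sum of $W(J)$ over the
$n$-element sets $J\supset\{x,x'\}$ for which $J\setminus\{x,x'\}$ is paired. The
sets $J$ which are themselves paired contribute at most $Z$. Any other such $J$
has exactly two runs of odd length. Let $s$ be the right end of the left one and
$t$ the left end of the right one, and put
\[
J_0:=J\setminus\{s,t\},\qquad J_1:=J_0\cup\{t-1,t\},\qquad J_2:=J_0\cup\{s,s+1\}.
\]
Both $J_1$ and $J_2$ are paired sets of $n$ elements. If $z,z+1\notin J_0$, then
\[
\bigl|\log|Q_{J_0}(z+1)/Q_{J_0}(z)|\bigr|
\le|\De\log h(z)|+\sum_{j=1}^NC/j\le C\log N,
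\]
by (H2). Apply this with $z=s$ and $z=t-1$. We find
\[
\frac{W(J_1)W(J_2)}{W(J)^2}
=\left|\frac{Q_{J_0}(t-1)\,Q_{J_0}(s+1)}{Q_{J_0}(t)\,Q_{J_0}(s)}\right|
\frac{(y_t-y_{t-1})(y_{s+1}-y_s)}{(y_t-y_s)^2}\ge N^{-C}.
\]
So $W(J)\le N^C\bigl(W(J_1)+W(J_2)\bigr)$. Each of $J_1,J_2$ differs from $J$ by
moving one particle, so a given paired set occurs at most $2(N+1)^2$ times. Hence
$S(x,x')\le N^C$, which proves the first bound.

Let $x_N'$ maximize $K(x,x)$ over $|x-x_N|\le\sqrt N$. Proposition
\ref{th:wave}, applied to $\tilde h$ and $x_N'$, gives $g\in\cV^\perp$ with
$|g|\le1$ and $g(x_N')=1$. Since $K(\,\cdot\,,x_N')\in\cV$, we get
$K(x_N',x_N')\le\sum_{x\ne x_N'}K(x,x_N')\le N^C$.
\qed

\medskip
The next proposition describes the possible limits of $S$. Its homogeneous case
$\gamma=0$ will improve the crude bound to a uniform one.

\begin{proposition}
\label{th:liou}
Let $\gamma\in\{0,1\}$. Let $T$ be a real skew symmetric kernel on $\ZZ$, with
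$T(a,b)\ge0$ for $a<b$ and $|T(a,b)|\le C_b(1+|a|)^p$. Suppose, for each $b$, that
the Fourier transform of $T(\,\cdot\,,b)$ is supported in $[-\ka,\ka]$ and that the
Fourier transform of
\[
a\mapsto T(a+1,b)-T(a-1,b)+\gamma\,\de_{a,b}
\]
vanishes on $(-\ka,\ka)$. Then $E(a,b):=T(a,b)-\gamma S_\ka(b-a)$ lies in
$\cW\otimes\cW$. If $\gamma=0$, then $T=0$.
\end{proposition}
\Proof
The bounded function $S_\ka(-a)$ has as Fourier transform the principal value of
$i/(2\sin\theta)$ on $(-\ka,\ka)$, and zero elsewhere. So $S_\ka(b-a)$ satisfies
both Fourier conditions with $\gamma=1$. Hence the Fourier transform of
$E(\,\cdot\,,b)$ is supported in $\{0,\pm\ka\}$, and near $0$ it is annihilated by
$\sin\theta$. Thus $E(\,\cdot\,,b)$ lies in the span of $1$ and
$a^je^{\pm i\ka a}$ ($j\le p$). By skew symmetry the same holds in the second
variable, so
\[
E(a,b)=\sum_{\lambda,\mu\in\{0,\pm\ka\}}p_{\lambda\mu}(a,b)\,e^{i(\lambda a+\mu b)}
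\]
with polynomials $p_{\lambda\mu}$. The polynomial $p_{00}$ is a constant, and hence
zero, again by skew symmetry.

Suppose $E\ne0$. Let $d$ be the highest degree of the $p_{\lambda\mu}$, and choose
reals $s<t$ such that their homogeneous parts of degree $d$ do not all vanish at
$(s,t)$. Along a subsequence of $j\to\infty$, the functions
\[
(a,b)\mapsto j^{-d}E\bigl(\lfloor js\rfloor+a,\lfloor jt\rfloor+b\bigr)
\]
converge pointwise to a nonzero trigonometric polynomial on $\ZZ^2$ with constant
term zero. If $d\ge1$ or $\gamma=0$, this limit is nonnegative, because $T\ge0$
above the diagonal and $S_\ka$ is bounded. But a nonnegative trigonometric
polynomial of mean zero has mean square zero, so it vanishes. This contradiction
shows that $E\ne0$ is possible only if $\gamma=1$ and $d=0$.
\qed

\medskip\noindent
{\bf Proof of Theorem \ref{th:main}(a)}\quad
We first show that $K(x_N,x_N)$ is bounded. Suppose that it tends to infinity
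along a subsequence. Put $p:=4C_0$, let $x_N'$ maximize
$K(x,x)(1+|x-x_N|)^{-p}$ over the window $|x-x_N|\le\sqrt N$, and put
$M_N:=K(x_N',x_N')$. Then
\[
K(x_N,x_N)\,(1+|x_N'-x_N|)^p\le M_N\le N^{C_0},
\]
so $M_N\to\infty$ and $|x_N'-x_N|\le N^{1/4}$. In the window we have
$K(x,x)\le M_N(1+|x-x_N'|)^p$. Use $K(x,x')^2\le K(x,x)K(x',x')$ in the window and
Proposition \ref{th:crude} outside it. For every fixed $b$ this gives
\begin{equation}
0\le K(x,x_N'+b)\le C_b\,M_N\,(1+|x-x_N'|)^p\qquad(x\in\Om).
\label{eq:temp}
\end{equation}
Along a further subsequence, $K(x_N'+a,x_N'+b)/M_N$ converges for all $a,b$ to a
kernel $K_\infty$ with $K_\infty(0,0)=1$. Then $S/M_N$ converges in the same sense to
$T(a,b)=Y'(\xi)(b-a)K_\infty(a,b)$. By \eqref{eq:basic}, \eqref{eq:temp} and
Proposition \ref{th:spec}, $T$ satisfies the assumptions of Proposition
\ref{th:liou} with $\gamma=0$. So $T=0$, and $K_\infty(a,0)=\de_{a,0}$. But the
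columns of $K$ lie in $\cV$, so the Fourier transform of $K_\infty(\,\cdot\,,0)$ is
supported in $[-\ka,\ka]$. This is a contradiction, because $\ka<\pi$.

The sequence $x_N$ was arbitrary, so $K(x,x)$ is bounded uniformly for
$|x-x_N|\le\sqrt N$. Thus \eqref{eq:temp} holds with $x_N'=x_N$ and $M_N=1$. Every
subsequence therefore has a further subsequence along which $S(x_N+a,x_N+b)$
converges to a kernel $T$ as in Proposition \ref{th:liou}, now with $\gamma=1$. So
$T(a,b)=S_\ka(b-a)+E(a,b)$ with $E\in\cW\otimes\cW$. Note that
$S_\ka(d)\to\frac14$ as $d\to+\infty$.

Let $\chi_a$ be the indicator of the event that $\{x_N+a,x_N+a+1\}$ is a pair of
$J$. By \eqref{eq:corr}, the covariances of the $\chi_a$ converge to a bounded
positive semidefinite kernel which satisfies \eqref{eq:cov}. Proposition
\ref{th:var} gives $E=0$. Hence $S(x_N+a,x_N+b)\to S_\ka(b-a)$ along the full
sequence, and (a) follows from \eqref{eq:corr}.
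\qed

\begin{remark}
One often prescribes $w$ in \eqref{eq:sympl} rather than $h$. Suppose that
$\psi:=\thalf\log w$ satisfies the conditions imposed on $\log h$ in (H1)--(H3),
that $\sum_x|\De^2\psi(x)|=O(\log N)$, and that $\De^3\psi=O(N^{-2})$ near $N\xi$.
Extend $\psi$ linearly beyond the right end, and put
\[
\log h:=(1-\thalf\De+\tfrac14\De^2)\psi+\phi,\qquad
\phi(x)+\phi(x+1)=-\tfrac14\De^3\psi(x),\quad \phi(x_N)=0.
\]
Then $h(x)h(x+1)=w(x)$. Also $\phi=O(\log N)$ everywhere and $\phi=O(1/N)$ near
$N\xi$. So $h$ satisfies (H1)--(H3), and the theorem applies to $w$.
\end{remark}

\section{The orthogonal ensembles}
\label{sec:O}
By Proposition \ref{th:dual}, the complement of $J$ in ensemble (O) is distributed
according to ensemble (S), with weight $\tilde h$ and equilibrium density $1-\rho$.
So Theorem \ref{th:main}(b) follows from part (a).

For ensemble (F) we apply Proposition \ref{th:wick} with $L(x,x')=\sgn(x'-x)$.
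Then $\Pf(L_J)=1$ for all $J$ of even size. If $n$ is odd, we first adjoin a site
$N+1$ and add its indicator function as a last row of $\Phi$. This site is then
always occupied, and the other particles have the required law. Let $s_a(x)$ be
$-1$ for $x<a$ and $1$ for $x\ge a$, so that $\sigma_a=\prod_{x\in J}s_a(x)$. Put
\[
A(a,b):=\sgn(b-a)-\lan s_a,Ss_b\ran\qquad(0\le a,b\le N+1).
\]
Pfaffian formulas for such parity variables are familiar from annihilating
particle systems; see Tribe \& Zaboronski \cite{TZ}.

\begin{proposition}
\label{th:spin}
For $a_1<\cdots<a_{2k}$ we have
\begin{equation}
\EE\,\sigma_{a_1}\cdots\sigma_{a_{2k}}=\Pf\bigl[A(a_i,a_j)\bigr].
\label{eq:spin}
\end{equation}
In particular $|A|\le1$. For each $b$, as functions of $x\in\Om$,
\begin{align}
A(x,b)-A(x+1,b)-\de_{x,b}-\de_{x+1,b}&\in\cV,
\label{eq:A1}\\
A(x,b)+A(x+1,b)-\de_{x,b}+\de_{x+1,b}&\perp\cV.
\label{eq:A2}
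\end{align}
\end{proposition}
\Proof
Put $f_i:=s_{a_i}$ and $f:=f_1\cdots f_{2k}$. We claim that
\[
f(x)L(x,x')f(x')=L(x,x')+\sum_{i<j}(-1)^{i+j}
\bigl(f_i(x)f_j(x')-f_j(x)f_i(x')\bigr).
\]
Indeed, let $x<x'$ and $P:=\{i: x<a_i\le x'\}$. The bracket equals $2$ if exactly
one of $i,j$ is in $P$, and $0$ otherwise. So the sum equals
$-2\bigl(\sum_{i\in P}(-1)^i\bigr)^2$, which is $-2$ for odd $|P|$ and $0$ for even
$|P|$. This proves the claim.

Replacing $L(x,x')$ by $f(x)L(x,x')f(x')$ multiplies $Z$ by the left-hand side of
\eqref{eq:spin}. By \eqref{eq:wick} this factor is
\[
\sum_P\,\Bigl(\prod_{i\in P}(-1)^i\Bigr)\Pf\bigl[\lan f_i,Sf_j\ran\bigr]_{i,j\in P}.
\]
This is the expansion of $\Pf[\sgn(j-i)-\lan f_i,Sf_j\ran]$ as the Pfaffian of a
sum, which gives \eqref{eq:spin}.

Finally, $s_x-s_{x+1}$ is twice the indicator function of $x$, and
$s_x+s_{x+1}=2L(x,\,\cdot\,)$. So the expressions in \eqref{eq:A1} and
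\eqref{eq:A2} equal $-2(Ss_b)(x)$ and $-2(LSs_b+s_b)(x)$, respectively. Now use
\eqref{eq:basic}. For odd $n$ the two statements persist after restriction to
$\Om$.
\qed

\medskip\noindent
{\bf Proof of Theorem \ref{th:main}(c)}\quad
Let $T(a,b)$ be a subsequential limit of the bounded kernels $A(x_N+a,x_N+b)$. Fix
$b$ and put $f(a):=T(a+b,b)$. Proposition \ref{th:spec}, applied to \eqref{eq:A1}
and \eqref{eq:A2}, gives
\[
(1-e^{i\theta})\hat f=1+e^{i\theta}\ \text{ outside }[-\ka,\ka],\qquad
(1+e^{i\theta})\hat f=1-e^{i\theta}\ \text{ on }(-\ka,\ka).
\]
The factors in front of $\hat f$ have no zeros on these sets. So $\hat f$ equals
$i\cot\frac\theta2$ on the first set and $-i\tan\frac\theta2$ on the second. Away
from $\pm\ka$ it thus agrees with the Fourier transform of $A_\ka(-a)$.

Consequently $E(a,b):=T(a,b)-A_\ka(b-a)$ is bounded and skew symmetric, and in each
variable its Fourier transform is supported in $\{\pm\ka\}$. Hence
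$E\in\cW\otimes\cW$. Also $A_\ka(d)\to0$ as $d\to\infty$. By \eqref{eq:spin}, the
limiting covariances of the variables $\sigma_{x_N+a}\sigma_{x_N+a+1}$ satisfy
\eqref{eq:cov}. Proposition \ref{th:var} gives $E=0$, and (c) follows from
\eqref{eq:spin}.
\qed

\begin{remark}
We have $S_\ka(1)=\thalf\rho(\xi)$ and $A_\ka(1)=1-2\rho(\xi)$, so the limit
processes have density $\rho(\xi)$. In (F), two given neighbouring sites are both
occupied with limiting probability $(\ka-\sin\ka)/\pi$. In (S), two given
neighbouring pairs both occur with limiting probability
$(2\ka^2+\ka\sin2\ka-4\sin^2\ka)/(4\pi^2)$. As $\ka\to0$ these behave like
$\ka^3/(6\pi)$ and $\ka^6/(45\pi^2)$, which reflects the level repulsion for
$\beta=1$ and $\beta=4$.
\end{remark}

\section{Symmetric plane partitions}
\label{sec:pp}
Let $(\pi_{ij})$ be a uniformly random symmetric plane partition in an
$n\times n\times l$ box. Equivalently, consider a lozenge tiling of half a hexagon
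with a free boundary along the axis. Its limit shape was obtained by Panova
\cite{Pa}. Put $N:=n+l-1$ and
\[
J:=\{\pi_{ii}+n-i: 1\le i\le n\}.
\]
The entries with $i\le j$ form a Gelfand-Tsetlin pattern whose top row is the
diagonal. By Weyl's dimension formula, $J$ is distributed according to ensemble
(F), with $y_x=x$ and $h=1$. The equilibrium density for $V=0$ was computed by
Rakhmanov \cite{Ra}:
\begin{equation}
\rho(u)=\frac2\pi\arctan\frac m{\sqrt{1-m^2-(2u-1)^2}}
\qquad\bigl(|2u-1|<\sqrt{1-m^2}\,\bigr),
\label{eq:rakh}
\end{equation}
and $\rho(u)=1$ elsewhere. Every point of the open interval in \eqref{eq:rakh} is a
bulk point. So Theorem \ref{th:main}(c) gives the local statistics along the whole
unfrozen part of the free boundary. For instance, at the centre of the regular
hexagon we have $m=\thalf$ and $\rho=\frac13$. There two neighbouring sites are both
occupied with limiting probability $\frac13-\frac{\sqrt3}{2\pi}$.

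If the plane partitions are weighted by $q^{\rm volume}$, with $q=e^{-c/N}$ and
$c>0$, then the diagonal $\lambda$ has as its weight the Schur function
$s_\lambda(q,q^3,\ldots,q^{2n-1})$. This is ensemble (F) with $Y(u)=-e^{-2cu}$ and
$h(x)=q^x$. Hence the same limit processes appear at its bulk points.

\end{document}
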